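# The conductor divides the discriminant

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Artin conductor of the middle cohomology of a smooth hypersurface over a discretely valued field is at most the valuation of the discriminant of any integral equation. There is no restriction on the degree, the dimension, the residue characteristic or the reduction. For plane curves this answers a question of Sutherland. We deduce it from a general theorem: for any morphism of regular schemes, including those of mixed characteristic, the conductor divisor of the pullback of a local system is at most the pullback of its conductor divisor.

## 1. Introduction

Let $R$ be a discrete valuation ring with fraction field $K$ and normalized valuation $v$. Let $\ell$ be a prime invertible in $R$. Write $a(V)$ for the Artin conductor of an $\ell$-adic Galois representation $V$ of $K$. When the residue field is perfect,
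$$a(V)=\dim V/V^{I}+\operatorname{Sw}(V),$$
where $I$ is the inertia group. The general definition is recalled in §2.

Fix $n\ge1$ and $d\ge2$. Let $\Delta$ be the discriminant of forms of degree $d$ in $x_0,\dots,x_n$, normalized to be irreducible over $\mathbb Z$. Poonen and Stoll [PS] characterized the forms with $v(\Delta(f))=1$, extending a consequence of Tate's algorithm. They also bounded $v(\Delta(f))$ below in terms of the singular locus of the reduction. For elliptic curves, the main arithmetic property of the discriminant is that the conductor divides it. We prove this for all hypersurfaces.

**Theorem A.** *Let $f\in R[x_0,\dots,x_n]$ be homogeneous of degree $d$ with $\Delta(f)\neq0$, and let $H$ be the hypersurface $f=0$. Then*
$$a\big(H^{n-1}(H_{\bar K},\mathbb Q_\ell)\big)\le v(\Delta(f)).$$
*In particular, the conductor of the Jacobian of a smooth plane curve over a number field divides the discriminant of every integral equation of the curve.*

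Equality holds, for example, for plane curves of degree $d\ge3$ with $v(\Delta(f))=1$. By [PS, Theorem 1.1] their reduction has a single node, so the Jacobian is semistable of toric rank one.

Now let $X$ be a regular noetherian scheme on which $\ell$ is invertible. Let $\mathcal F$ be a lisse sheaf of $\mathbb Q_\ell$-vector spaces, or of finite $\mathbb Z_\ell$-modules, on a dense open $U\subset X$. Its *conductor divisor* is
$$\operatorname{Art}_X(\mathcal F)=\sum_D a_D(\mathcal F)\,D,$$
where $D$ runs over the prime divisors of $X$ and $a_D$ is the Artin conductor for the valuation defined by $D$.

**Theorem B.** *Let $g:Y\to X$ be a morphism of regular noetherian schemes with $g^{-1}(U)$ dense in $Y$. Then*
$$\operatorname{Art}_Y(g^*\mathcal F)\le g^*\operatorname{Art}_X(\mathcal F).$$

Thus, in any arithmetic family over a regular base, the conductor of every member is bounded by data at the generic points of the branch divisor. In Theorem A that generic point has characteristic zero. So a tame computation controls the wild ramification at every prime.

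In §7 we also deduce the analogue of Theorem A for other families, including hyperelliptic curves in residue characteristic 2, and a version of Theorem B for Swan conductors.

### Previous results

For elliptic curves, Theorem A follows from the Ogg–Saito formula [Sa1]. Conductor–discriminant inequalities are known in genus 2 (Liu [Li1]), for hyperelliptic curves in odd residue characteristic (Obus–Srinivasan [OS]), and for cyclic covers of $\mathbb P^1$ of degree prime to the residue characteristic [Cy]. Those results also bound the number of components of a regular model, which ours do not.

Sutherland's question for plane curves is recorded in [BKSW, §5.2], where it is answered for Picard curves in residue characteristic $\ne2,3$. Further results in genus 3 are in [Ci, §6] and [LF, Proposition 5.2]. When the model $f=0$ is regular, the discriminant is related to the conductor through Bloch's conductor formula; see Eriksson [Er]. In Theorem A the model need not be regular, normal or even flat.

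For smooth varieties over a perfect field, the analogue of Theorem B for total dimension divisors is due to Saito and to Hu–Yang [HY]. Hu [Hu] treats Swan conductors in that setting. These results belong to the circle of the Deligne–Laumon semicontinuity theorem [La], which compares conductors of local fields of equal characteristic. In rank one, Kato's theory [Ka2] is available in all characteristics. The main new content of Theorem B is the case of arbitrary rank in mixed characteristic.

### Method

Over $\mathbb C[[\pi]]$ one would perturb $f$ so that the $\pi$-disc meets the discriminant in $v(\Delta(f))$ simple points. One would then compare the monodromy around the boundary with the monodromy around those points.

We do the same over any $R$, using rings such as the Hahn series ring $R((t^{\mathbb R}))$. This behaves like a ring of functions on an open disc whose coordinate is the uniformizer of $R$, although it has no field of constants. We show that covers of this disc have no defect (§4). We then show that conductors are subadditive on its subdiscs (§5). The only cohomological input to this step is the Grothendieck–Ogg–Shafarevich formula over the residue field.

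The view of $p$ as a coordinate on a disc is that of Fargues–Fontaine [FF] and Kedlaya [Ke]. Quotients of Hahn series rings appear in [Po]. Swan conductors of rank two valuations, and their description by derivations, come from Kato [Ka1] and Huber [Hub]. Their variation on ordinary rigid discs was studied by Ramero [Ram].

## 2. Conductors

Let $K$ be a discretely valued field of residue characteristic $\neq\ell$. Let $G^r$ and $G^r_{\log}$ be the Abbes–Saito filtrations [AS] of the absolute Galois group of its completion. The group $G^r$ is the inertia group for $0<r\le1$, and it lies in wild inertia for $r>1$. For a perfect residue field, $G^{r+1}=G^r_{\log}$ is the classical upper numbering.

Let $M$ be a continuous representation on a finite $\mathbb Z_\ell$-module or a finite-dimensional $\mathbb Q_\ell$-vector space. Write $\lambda$ for length or dimension respectively. Put
$$a(M)=\int_0^\infty\lambda(M/M^{G^r})\,dr,\qquad \operatorname{Sw}(M)=\int_0^\infty\lambda(M/M^{G^r_{\log}})\,dr .$$
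Wild inertia acts through a finite quotient, so the integrands are step functions of bounded support. We use three known facts.

**(F1)** If $K'/K$ is an extension of discretely valued fields with ramification index $e$, then $a(M|_{K'})\le e\,a(M)$.

Indeed, $G_{K'}^{er}$ maps into $G_K^r$. To see this from [AS, §3.1], assume the fields complete and let $L/K$ be finite Galois. Choose generators $Z$ of $\mathcal O_L$ over $\mathcal O_K$. Let $X_Z^r$ be the affinoid on which all relations among them have valuation $\ge r$. Then $\sigma\in\operatorname{Gal}(L/K)^r$ if and only if the points $1$ and $\sigma$ lie in the same geometric component of $X_Z^r$. Enlarge $Z$ to generators $Z'$ of $\mathcal O_{LK'}$ over $\mathcal O_{K'}$. Projection maps $X^{er}_{Z'}$ into the base change of $X_Z^r$, which gives the inclusion.

**(F2)** There is an extension $K'/K$ with $e=1$ and perfect residue field that preserves all Artin conductors. If $K$ has perfect residue field, every extension with $e=1$ and perfect residue field does so.

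The second statement is classical. For the first, [Sa2, Proposition 1.1.10 and Corollary 4.2.5] gives such a $K'$ with $G^r_{K'}\to G^r_K$ surjective for $r>1$. Tame inertia also surjects, because $e=1$.

**(F3)** We have $\operatorname{Sw}(M)\le a(M)\le\operatorname{Sw}(M)+\lambda(M)$. A finite tame extension of index $e$ multiplies $\operatorname{Sw}$ by $e$ [AS, Proposition 3.15].

For Theorem A over a perfect residue field, only classical ramification theory is needed.

## 3. Hahn discs

### Two lemmas on norms

A *norm* on an abelian group is a function $\nu$ to $\mathbb R\cup\{\infty\}$ with $\nu(a-b)\ge\min(\nu(a),\nu(b))$ and $\nu^{-1}(\infty)=\{0\}$. A *ball* is a set $\{b:\nu(b-a)\ge\gamma\}$. The group is *spherically complete* if every chain of balls has a common point. It suffices to check this for decreasing sequences. The property passes to finite direct sums with the minimum norm.

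**Lemma 3.1.** *Let $\phi:N_1\to N_2$ be a homomorphism of normed groups with $\nu(\phi a)\ge\nu(a)$, and let $N_1$ be spherically complete. Suppose that for each nonzero $b\in N_2$ there is $c\in N_1$ with $\nu(c)\ge\nu(b)$ and $\nu(b-\phi c)>\nu(b)$. Then each $b\in N_2$ equals $\phi(a)$ for some $a$ with $\nu(a)\ge\nu(b)$.*

*Proof.* This is the standard approximation argument. Put $\mathsf B(a)=\{a':\nu(a'-a)\ge\nu(b-\phi a)\}$. If $a'\in\mathsf B(a)$, then $\nu(b-\phi a')\ge\nu(b-\phi a)$, so $\mathsf B(a')\subset\mathsf B(a)$. By spherical completeness and Zorn's lemma there is a minimal ball $\mathsf B(a)\subset\mathsf B(0)$. If $b\ne\phi a$, the hypothesis gives $a'\in\mathsf B(a)$ with $\nu(b-\phi a')>\nu(b-\phi a)$. Then $a\notin\mathsf B(a')$, contradicting minimality. ∎

A *$t$-ring* is a nonzero commutative ring $E$ with a norm $v$ satisfying $v(fg)=v(f)+v(g)$, together with a homomorphism $\mathbb R\to E^\times$, $\gamma\mapsto t^\gamma$, such that $v(t^\gamma)=\gamma$. Its *reduction* is the domain $\bar E=\{v\ge0\}/\{v>0\}$. The *leading coefficient* of $f\ne0$ is $\operatorname{lc}f=\overline{t^{-v(f)}f}$.

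For example, let $S$ be a domain. The series $\sum s_\gamma t^\gamma$ with $s_\gamma\in S$ and well-ordered support in $\mathbb R$ form a $t$-ring $S((t^{\mathbb R}))$ with reduction $S$. It is spherically complete, because a chain of balls prescribes compatible truncations of a series.

**Lemma 3.2.** *Let $E$ be a $t$-ring, and let $g\in E$ have $v(g)=0$ and $\bar g$ prime in $\bar E$. Call $f\ne0$ reduced if $\bar g\nmid\operatorname{lc}f$.*

1. *A nonzero $f$ has maximal norm in $f+gE$ if and only if it is reduced.*
2. *If each nonzero coset contains a reduced element, then $E/gE$, normed by the maximum over each coset, is a $t$-ring with reduction $\bar E/\bar g$.*
3. *If $E$ is spherically complete, the hypothesis of (2) holds and $E/gE$ is spherically complete.*

*Proof.* One can raise the norm of $f$ by subtracting a multiple of $g$ exactly when $\bar g\mid\operatorname{lc}f$. This proves (1). Part (2) follows, since products of reduced elements are reduced.

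For (3), note that $gE$ is isometric to $E$. The nonempty sets $\{h\in gE:v(f-h)\ge\gamma\}$ form a chain of balls in $gE$, and a common point maximizes $v(f-h)$. Finally, a decreasing sequence of balls in $E/gE$ lifts, one ball at a time, to a decreasing sequence in $E$. ∎

### Points

Until the end of §5, $R$ is complete and its residue field $k$ is algebraically closed. A *Hahn disc* over $R$ is a spherically complete $t$-ring $(\mathcal O,v_0)$ with reduction $R$. Fix one, and put
$$\mathcal A=\{f\in\mathcal O:v_0(f)\ge0\},\qquad\Omega=\operatorname{Frac}\mathcal O,\qquad\deg f=v(\operatorname{lc}f).$$
A *parameter* is an element $\xi\in\mathcal O$ with $v_0(\xi)=0$ and $\deg\xi=1$. A *point* is a parameter up to multiplication by $\mathcal A^\times$.

**Lemma 3.3.** *The ring $\mathcal O$ is a principal ideal domain, and its units are the elements of degree $0$. For a parameter $\xi$, the quotient $\mathcal O/\xi$ is an algebraically closed field of characteristic $0$ or $\operatorname{char}k$. Each nonzero $f\in\mathcal O$, of degree $m$ say, has an expansion*
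$$f=\sum_{i=0}^m u_i\xi^i,\qquad u_i\in\mathcal O^\times\cup\{0\},\qquad v_0(u_m)=v_0(f)<v_0(u_i)\ \text{ for }i<m. \tag{3.1}$$

*Proof.* In a nonzero ideal $J$ choose any $f$ of least degree, scaled so that $v_0(f)=0$. Its leading coefficient divides that of every nonzero element of $J$. Lemma 3.1, applied to multiplication by $f$, gives $J=f\mathcal O$. Taking $J=\mathcal O$ shows that elements of degree $0$ are units. The converse holds because degree is additive.

Apply Lemma 3.2 with $g=\xi$. The reduced elements are the units. So $\mathcal O/\xi$ is a spherically complete valued field with value group $\mathbb R$ and residue field $k$. A finite extension has the same value group and residue field, and is therefore trivial by Lemma 3.1.

We prove (3.1) by induction on $m$, the case $m=0$ being clear. If $m>0$, then $f$ is not reduced. So $f=u_0+q\xi$, where $u_0$ is zero or a unit and $v_0(u_0)>v_0(f)$. Then $v_0(q)=v_0(f)$ and $\deg q=m-1$. ∎

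Distinct points give distinct primes of $\mathcal O$. By additivity of degree,
$$\sum_\xi\operatorname{ord}_\xi f\le\deg f\qquad(0\ne f\in\mathcal O). \tag{3.2}$$

### Gauss valuations

Fix a parameter $\xi$ and a real number $s>0$. Give $\mathcal O[Z]$ the Gauss norm, whose reduction is $R[Z]$. Apply Lemma 3.2 to $g=\xi-t^sZ$. Here $\bar g$ is a uniformizer of $R$, and $\mathcal O[Z]/g=\mathcal O$. By (3.1), each nonzero $f$ has the reduced representative $\sum u_it^{is}Z^i$. Hence
$$v_{\xi,s}(f)=\min_i\big(v_0(u_i)+is\big) \tag{3.3}$$
is a well-defined valuation on $\mathcal O$. Its unit ball is $\mathcal A[\xi/t^s]$, and its reduction is $k[z]$, where $z$ is the class of $\xi/t^s$. We extend it to $\Omega$, where its residue field is $k(z)$, and we put $v_{\xi,0}=v_0$.

For $f\in\Omega^\times$, the function $s\mapsto v_{\xi,s}(f)$ is continuous and piecewise affine on $[0,\infty)$, with finitely many pieces. Its slope for large $s$ is $\operatorname{ord}_\xi f$. Write $\partial^+$ and $\partial^-$ for right and left derivatives, and define
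$$\mathbf v^\pm_{\xi,r}(f)=\Big(v_{\xi,r}(f),\ \pm\,\partial^\pm v_{\xi,s}(f)\big|_{s=r}\Big)\in\mathbb R\times\mathbb Z .$$
Here $r\ge0$ for the plus sign and $r>0$ for the minus sign. We order $\mathbb R\times\mathbb Z$ lexicographically.

These are valuations. Indeed, $\mathbf v^+_{\xi,0}=(v_0,\deg)$ by (3.1). For $r>0$ and $c\in\mathbb P^1(k)$, define the composite valuation
$$\mathbf v_c(f)=\big(v_{\xi,r}(f),\ \operatorname{ord}_{z=c}\operatorname{lc}f\big), \tag{3.4}$$
with the leading coefficient taken for $v_{\xi,r}$. Formula (3.3) shows that $\mathbf v^+_{\xi,r}$ is the case $c=0$ and $\mathbf v^-_{\xi,r}$ is the case $c=\infty$.

### Subdiscs

For parameters $\xi,\eta$, let $\rho(\xi,\eta)\in(0,\infty]$ be the norm of $\eta$ in $\mathcal O/\xi$. Equivalently, (3.1) gives $\eta=u_0+u_1\xi$ with $u_1\in\mathcal A^\times$, and $\rho(\xi,\eta)=v_0(u_0)$. It follows that
$$\rho(\xi,\eta)\ge r\iff\xi\mathcal A+t^r\mathcal A=\eta\mathcal A+t^r\mathcal A .$$
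So $e^{-\rho}$ is an ultrametric on the set of points. An *open disc* is a set
$$B(\xi,r)=\{\eta:\rho(\xi,\eta)>r\},\qquad 0\le r<\infty.$$
The set determines $r$, since $\rho(\xi,\xi+t^s)=s$. The disc $B(\xi,0)$ consists of all points.

**Lemma 3.4.**

1. *The valuation $\mathbf v_B=\mathbf v^+_{\xi,r}$ depends only on the disc $B=B(\xi,r)$.*
2. *For $r>0$, the set $\{\eta:\rho(\xi,\eta)\ge r\}$ is a disjoint union of open discs $B_c$, indexed by $c\in k$, with $\mathbf v_{B_c}=\mathbf v_c$.*
3. *Every nonempty chain of open discs has a common point.*

*Proof.* If $\rho(\xi,\eta)\ge s>0$, then $\mathcal A[\xi/t^s]=\mathcal A[\eta/t^s]$, so $v_{\xi,s}=v_{\eta,s}$. This proves (1).

The points in (2) are represented by $\eta=\xi-bt^r$ with $b\in\mathcal A$. Two of them satisfy $\rho>r$ exactly when their coefficients $b$ have the same image $c\in k$. The class of $\eta/t^r$ in $k[z]$ is $z-c$. This proves (2).

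For (3), it suffices to treat a nested sequence $B(\xi_j,r_j)$ with $r_j$ strictly increasing. Rescale the $\xi_j$ successively so that $v_0(\xi_{j+1}-\xi_j)>r_j$. The balls $\{f:v_0(f-\xi_j)\ge r_j\}$ are then nested. A common element of them is a parameter lying in every $B(\xi_j,r_j)$. ∎

## 4. Covers have no defect

Fix a finite Galois extension $L/\Omega$ with group $G$. The next result plays the role of the Grauert–Remmert stability theorem.

**Proposition 4.1.** *Let $r>0$. Let $w$ extend $v_{\xi,r}$ to $L$, with decomposition group $\Gamma$ and residue field $\bar L_w$. Then $[\bar L_w:k(z)]=|\Gamma|$.*

*Proof.* The ring $\mathcal O$ is only assumed spherically complete for $v_0$, so we use $v_0$ and $v_{\xi,r}$ together. Let $W$ be the finite set of extensions to $L$ of these two valuations. Put
$$\nu=\min_{u\in W}u,\qquad \tilde L=\prod_{u\in W}\bar L_u .$$
The norm $\nu$ is $G$-invariant. An element $b$ with $\nu(b)\ge0$ has a reduction $\bar b\in\tilde L$, which vanishes exactly when $\nu(b)>0$. On $\mathcal O$ we have $v_{\xi,r}\ge v_0$, so $\nu=v_0$ there. In particular $\tilde L$ is an $R$-algebra.

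Put $y=t^r/\xi$, so that $v_0(y)=r$ and $v_{\xi,r}(y)=0$. By (3.1) and (3.3), for $m\ge0$,
$$\{f\in\xi^{-m}\mathcal O:\nu(f)\ge0\}=\sum_{j=0}^m\mathcal A\,y^j. \tag{4.1}$$

Let $\mathcal B$ be the integral closure of $\mathcal O$ in $L$. Let $N_m\subset\tilde L$ be the set of reductions of elements $b\in\xi^{-m}\mathcal B$ with $\nu(b)\ge0$. Consider the graded rings
$$S=R[T,\bar yT]\ \subset\ S'=\bigoplus_{m\ge0}N_mT^m\ \subset\ \tilde L[T].$$

*Step 1: $S'$ is a finite $S$-module.* For $b$ as above, the $i$-th elementary symmetric function of its conjugates lies in $\xi^{-im}\mathcal O$ and has $\nu\ge0$. By (4.1), $\bar bT^m$ is therefore integral over $S$.

The image of $S$ in $\bar L_u[T]$ is either $R[T]$ or $k[T,T/z]$. This is an excellent domain, and $\bar L_u(T)$ is finite over its fraction field. So its integral closure in $\bar L_u(T)$ is a finite $S$-module. The ring $S'$ embeds in the product of these integral closures, and $S$ is noetherian. This proves the claim.

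*Step 2: lifting generators.* Choose homogeneous generators $\bar e_iT^{m_i}$ of $S'$ over $S$, with $e_i\in\xi^{-m_i}\mathcal B$ and $\nu(e_i)\ge0$. For each $m$, consider the map
$$\bigoplus_{i}\ \bigoplus_{0\le j\le m-m_i}\mathcal O\longrightarrow\xi^{-m}\mathcal B,\qquad(a_{ij})\longmapsto\sum a_{ij}y^je_i .$$
It does not decrease norms, and it is surjective on reductions. Scaling by powers of $t$ shows that Lemma 3.1 applies. Hence every $b\in\mathcal B[1/\xi]$ with $\nu(b)\ge0$ lies in $\sum_i\mathcal A[y]e_i$.

*Step 3: localization.* Let $\Omega^\circ$ be the valuation ring of $v_{\xi,r}$, with maximal ideal $\mathfrak m$. Let $L^\circ$ be the set of $b\in L$ with $u(b)\ge0$ for all $u$ extending $v_{\xi,r}$.

Given $b\in L^\circ$, choose $h\in\mathcal O$ with $hb\in\mathcal B$ and $v_{\xi,r}(h)=0$. Since $v_0(y)>0$, we have $\nu(y^Nhb)\ge0$ for large $N$. As $y^Nh$ is a unit of $\Omega^\circ$, Step 2 gives $b\in\sum\Omega^\circ e_i$.

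Thus $L^\circ$ is a finitely generated torsion-free module over a valuation ring. It is therefore free, of rank $|G|$. Scaling by powers of $t$ shows that $\mathfrak mL^\circ$ is the kernel of $L^\circ\to\prod_{u\mid v_{\xi,r}}\bar L_u$. Hence $|G|\le[G:\Gamma]\,[\bar L_w:k(z)]$. The reverse inequality is the fundamental inequality of valuation theory. ∎

## 5. Subadditivity of conductors

Let $p$ be the characteristic exponent of $k$, and let $M$ be a finite $\mathbb Z_\ell[G]$-module (that is, of finite cardinality). Assume that $L/\Omega$ is unramified at $v_0$. The residue field of $v_0$ is $K$, so the Galois group of $K$ acts on $M$ through a decomposition group. Call this representation $M_K$.

For a point $\xi$, let $a_\xi(M)$ be the Artin conductor at the discrete valuation $\operatorname{ord}_\xi$. It vanishes for all but finitely many $\xi$, since $\mathcal O$ is a principal ideal domain.

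**Theorem 5.1.** $\displaystyle a(M_K)\le\sum_\xi a_\xi(M)$.

### Conductors of valuations

Let $\mathbf v$ be a valuation of $\Omega$ with value group $\mathbb R\times\mathbb Z$ or $\mathbb Z$. Let $\mathbf w$ be an extension to $L$, with values in $\mathbb R\times\mathbb Q$ or $\mathbb Q$, and let $\mathbf w'$ be its last coordinate. Let $I\subset G$ be the stabilizer of $\mathbf w$. The decomposition field $L^I$ has the same value group as $\Omega$, so the ramification index of $\mathbf w$ is at most $|I|$.

Call $\varpi\in L^\times$ a *generator* if $\mathbf w'(\varpi)=\pm1/|I|$. Call $\mathbf v$ *good* if a generator exists.

**Lemma 5.2.** *If $\varpi$ is a generator and $1\ne\sigma\in I$, then $\sigma\varpi\ne\varpi$ and*
$$\mathbf w(\sigma\varpi/\varpi-1)=\min_{f\in L^\times}\mathbf w(\sigma f/f-1).$$

*Proof.* The powers $\varpi^i$ with $0\le i<|I|$ have distinct values modulo the value group of $L^I$. So they form a basis of $L/L^I$, and in particular $\sigma\varpi\neq\varpi$. For $f=\sum c_i\varpi^i$ with $c_i\in L^I$, we have $\mathbf w(f)=\min\mathbf w(c_i\varpi^i)$. Put $u=\sigma\varpi/\varpi$, which is a unit. Then $\sigma f-f=\sum c_i\varpi^i(u^i-1)$ and $\mathbf w(u^i-1)\ge\mathbf w(u-1)$. ∎

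Thus $j(\sigma)=\mathbf w'(\sigma\varpi/\varpi-1)$ is independent of the generator, and $j(\sigma^{-1})=j(\sigma)$.

Let $\beta_M$ be the Brauer character of the semisimplification of $M$. On a $p$-subgroup $Q$, it is the character of a complex representation of dimension $\lambda(M)$. For each subgroup $P\subset Q$, the $P$-invariants of that representation have dimension $\lambda(M^P)$. For good $\mathbf v$, define the real numbers
$$\operatorname{Sw}_{\mathbf v}(M)=\sum_{\sigma}j(\sigma)\big(\lambda(M)-\beta_M(\sigma)\big),\qquad a_{\mathbf v}(M)=\lambda(M/M^I)+\operatorname{Sw}_{\mathbf v}(M). \tag{5.1}$$
The sum is over the nontrivial $\sigma\in I$ of $p$-power order. These numbers do not depend on $\mathbf w$, since all extensions are conjugate. They may be negative.

For a discrete valuation with algebraically closed residue field, (5.1) is the classical formula [Se, Ch. VI]. So $\operatorname{ord}_\xi$ is good, with conductor $a_\xi(M)$.

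The valuation $(v_0,\deg)$ is also good, with conductor $a(M_K)$. Indeed, $v_0$ is unramified in $L$, and the residue extension of $K$ is totally ramified. A lift of a uniformizer of that extension is a generator, and (5.1) becomes the classical formula over $K$.

### The inequality at one radius

**Proposition 5.3.** *Fix $\xi$ and $r>0$. The valuations $\mathbf v_c$ of (3.4) are good for all $c\in\mathbb P^1(k)$. Write $a_c$, $\operatorname{Sw}_c$ and $I_c$ for the associated objects. Then $a_c(M)=0$ for all but finitely many $c$, and*
$$\lambda(M/M^{I_\infty})-\operatorname{Sw}_\infty(M)\le\sum_{c\in k}a_c(M). \tag{5.2}$$

*Proof.* Take $w$ and $\Gamma$ as in Proposition 4.1. Write $\bar L_w=k(C)$, where $C$ is a smooth projective curve of genus $g_C$. Let $P$ be the kernel of the action of $\Gamma$ on $C$, and put $\bar\Gamma=\Gamma/P$.

By general valuation theory, $k(C)/k(z)$ is normal with automorphism group $\bar\Gamma$. By Proposition 4.1, the map $C/\bar\Gamma\to\mathbb P^1$ is then purely inseparable of degree $|P|$. So $P$ is a $p$-group, and $C/\bar\Gamma$ is a projective line. We identify its points with $\mathbb P^1(k)$.

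Let $q\in C(k)$ lie over $c$. Let $I_q\subset\Gamma$ be its stabilizer, and put $\bar I_q=I_q/P$. The ramification index of $C\to\mathbb P^1$ at $q$ is $|I_q|$. Hence
$$f\longmapsto\big(w(f),\ \operatorname{ord}_q(\operatorname{lc}f)/|I_q|\big)$$
extends $\mathbf v_c$ and has stabilizer $I_q$. Any lift $\varpi$ of a uniformizer $\bar\varpi$ at $q$ is a generator. Thus $\mathbf v_c$ is good.

We next compute $j$. For $\sigma\in I_q\setminus P$, with image $\bar\sigma\in\bar I_q$,
$$|I_q|\,j(\sigma)=i_q(\bar\sigma)-1,\qquad\text{where }i_q(\bar\sigma)=\operatorname{ord}_q(\bar\sigma\bar\varpi-\bar\varpi). \tag{5.3}$$
This vanishes unless $\sigma$ has $p$-power order.

For $1\ne\sigma\in P$, put $\delta=\min_{f\in L^\times}w(\sigma f/f-1)$. By Lemma 5.2 this minimum is finite and is attained at each $\varpi$ above. It is positive because $\sigma$ acts trivially on $C$. Therefore
$$\theta_\sigma(\bar f)=\overline{t^{-\delta}(\sigma f-f)}\qquad(w(f)\ge0)$$
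is a well-defined nonzero $k$-derivation of $k(C)$. It is a rational vector field on $C$, so
$$|I_q|\,j(\sigma)=\operatorname{ord}_q\theta_\sigma-1,\qquad\sum_q\operatorname{ord}_q\theta_\sigma=2-2g_C. \tag{5.4}$$

As a $\Gamma$-module, $M=M^P\oplus M'$ with $(M')^P=0$. Both sides of (5.2) are defined and additive for $\Gamma$-modules. So we may treat the two summands separately.

*Case 1: $P$ acts trivially on $M$.* Then $M$ defines a lisse sheaf on a dense open subset of $C/\bar\Gamma$. By (5.3), $a_c$ and $\operatorname{Sw}_c$ are its classical conductors. Let $\mathcal G$ be its underived direct image on $(C/\bar\Gamma)\setminus\{\infty\}\cong\mathbb A^1$. The Grothendieck–Ogg–Shafarevich formula [Ray], which holds for lengths by dévissage, gives
$$\lambda(M)-\operatorname{Sw}_\infty(M)-\sum_{c\in k}a_c(M)=\chi(\mathbb A^1,\mathcal G).$$
Since $H^2(\mathbb A^1,\mathcal G)=0$, the right side is at most $\lambda(M^\Gamma)\le\lambda(M^{I_\infty})$. This is (5.2).

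*Case 2: $M^P=0$.* Write $\lambda=\lambda(M)$. For every $\sigma\in\Gamma$ of $p$-power order we have $\sum_{\tau\in P}\beta_M(\sigma\tau)=0$. Indeed, $\sum_{\tau\in P}\tau$ annihilates the corresponding complex representation of the $p$-group $\langle\sigma,P\rangle$. In particular,
$$\sum_{1\ne\sigma\in P}\big(\lambda-\beta_M(\sigma)\big)=|P|\lambda.$$

Let $d_q=\sum_{1\ne\bar\sigma\in\bar I_q}i_q(\bar\sigma)$ be the different exponent of $C\to C/\bar\Gamma$ at $q$. Summing (5.1) over cosets of $P$, and using (5.3) and (5.4), we get
$$
\begin{aligned}
|I_q|\,a_c(M)&=|I_q|\lambda+|P|\lambda\,\big(d_q-|\bar I_q|+1\big)+\sum_{1\ne\sigma\in P}(\operatorname{ord}_q\theta_\sigma-1)\big(\lambda-\beta_M(\sigma)\big)\\
&=|P|\lambda\,d_q+\sum_{1\ne\sigma\in P}\operatorname{ord}_q(\theta_\sigma)\big(\lambda-\beta_M(\sigma)\big).
\end{aligned}
$$
This vanishes for all but finitely many $q$. Now sum over all $q$. By (5.4) and the Riemann–Hurwitz formula,
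$$|\Gamma|\sum_{c\in\mathbb P^1(k)}a_c(M)=|P|\lambda\Big(\sum_qd_q+2-2g_C\Big)=2|\Gamma|\lambda .$$
Since $M^{I_\infty}=0$, we have $a_\infty(M)=\lambda+\operatorname{Sw}_\infty(M)$. So (5.2) holds with equality. ∎

For every open disc $B$ we can now define $a(B)=a_{\mathbf v_B}(M)$.

### Varying the radius

**Proposition 5.4.** *Fix $\xi$, and consider one of the following limits.*

1. *$s\downarrow r$ with $0\le r<\infty$. Put $\mathbf v=\mathbf v^+_{\xi,r}$ and $\varepsilon=1$.*
2. *$s\uparrow r$ with $0<r<\infty$. Put $\mathbf v=\mathbf v^-_{\xi,r}$ and $\varepsilon=-1$.*
3. *$s\to\infty$. Put $\mathbf v=\operatorname{ord}_\xi$ and $\varepsilon=1$.*

*Let $I$ be the stabilizer of an extension of $\mathbf v$. For all $s$ sufficiently near the limit, on the indicated side,*
$$a(B(\xi,s))=\lambda(M/M^I)+\varepsilon\operatorname{Sw}_{\mathbf v}(M).$$

*Proof.* Suppose that the formula fails along a strictly monotone sequence $s_n$ tending to the limit. Choose extensions $\mathbf w_n$ of $\mathbf v^+_{\xi,s_n}$ to $L$. Fix a nonprincipal ultrafilter on $\mathbb N$. In this proof, "almost all $n$" refers to that ultrafilter.

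We claim that each $f\in L^\times$ has a unique affine function $\Phi_f$, with slope $\Phi_f'$, such that
$$\mathbf w_n(f)=(\Phi_f(s_n),\Phi_f')\quad\text{for almost all }n.$$
Uniqueness is clear. For $f\in\Omega^\times$, existence follows from piecewise affineness. In general, take a nontrivial relation $\sum c_if^i=0$ over $\Omega$. For each $n$, two nonzero terms have the same $\mathbf w_n$-value. One pair $i<i'$ works for almost all $n$, and we take $\Phi_f=\Phi_{c_i/c_{i'}}/(i'-i)$.

Put $\mathbf w(f)=(\Phi_f(r),\varepsilon\Phi'_f)$ in cases 1 and 2, and $\mathbf w(f)=\Phi_f'$ in case 3. We have $\Phi_{fg}=\Phi_f+\Phi_g$. Also, if $\Phi_f(s_n)\ge\Phi_g(s_n)$ for almost all $n$, then $\mathbf w(f)\ge\mathbf w(g)$. Hence $\mathbf w$ is a valuation extending $\mathbf v$. We may take $I$ to be its stabilizer.

The stabilizer of $\mathbf w_n$ is one fixed subgroup $J$ for almost all $n$. For $\sigma\in J$ we have $\Phi_{\sigma f}=\Phi_f$, so $J\subset I$.

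Since $\mathbf v$ is good, $\mathbf w$ has a generator $\varpi$. For almost all $n$ we have $\mathbf w_n'(\varpi)=\pm1/|I|$. The ramification index of $\mathbf w_n$ is thus at least $|I|$, and it is at most $|J|$. So $J=I$, and $\varpi$ is also a generator for $\mathbf w_n$.

Finally, apply the claim to the finitely many elements $\sigma\varpi/\varpi-1$ with $1\ne\sigma\in I$. This gives $j_{\mathbf w_n}=\varepsilon j_{\mathbf w}$ for almost all $n$. So the formula holds for almost all $s_n$, a contradiction. ∎

### Proof of Theorem 5.1

For an open disc $B$, put $m(B)=\sum_{\eta\in B}a_\eta(M)$. Call $B$ *bad* if $a(B)>m(B)$. The theorem says that the disc of all points is not bad. We show that no disc is bad.

Otherwise, choose a maximal nonempty chain of bad discs. By Lemma 3.4(3) it has a common point $\xi$. So it has the form $\{B(\xi,s):s\in\Sigma\}$. Put $r=\sup\Sigma$. Recall that only finitely many $a_\eta(M)$ are nonzero.

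*Suppose $r\in\Sigma$.* For $s$ slightly larger than $r$, the discs $B(\xi,s)$ and $B(\xi,r)$ have the same $m$. By Proposition 5.4(1) they have the same $a$. So $B(\xi,s)$ is bad, contradicting maximality.

*Suppose $r\notin\Sigma$ and $r<\infty$.* Take $s\in\Sigma$ close to $r$, and let $B_c$ be the discs of Lemma 3.4(2). Propositions 5.3 and 5.4(2) give
$$\sum_{c\in k}a(B_c)\ \ge\ a(B(\xi,s))\ >\ m(B(\xi,s))=\sum_{c\in k}m(B_c).$$
So some $B_c$ is bad. It is strictly contained in every member of the chain, contradicting maximality.

*Suppose $r=\infty$.* For large $s\in\Sigma$, Proposition 5.4(3) gives $a(B(\xi,s))=a_\xi(M)=m(B(\xi,s))$. This contradicts badness. ∎

## 6. Proof of Theorem B

We first deform a given $R$-point to a Hahn disc that avoids all points of codimension at least two.

**Lemma 6.1.** *Let $A$ be a regular local ring and $A\to R$ a local homomorphism to a complete discrete valuation ring. There are a complete extension $R'$ of $R$ with ramification index $1$ and algebraically closed residue field, a Hahn disc $\mathcal O$ over $R'$, and a homomorphism $A\to\mathcal A\subset\mathcal O$, such that:*

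1. *the composite $A\to\mathcal A\to R'$ is the given map;*
2. *every prime of $\mathcal O$ contracts to a prime of $A$ of height at most $1$.*

*Proof.* By the Cohen factorization theorem [AFH, Theorem 1.1], the map factors as $A\to A_1\twoheadrightarrow R$. Here $A_1$ is a complete noetherian local ring, and $A\to A_1$ is flat and local with regular closed fibre. So $A_1$ is regular. It has regular parameters $y_1,\dots,y_m,\pi$ with $R=A_1/(y_1,\dots,y_m)$.

Form the deformation to the normal cone,
$$A_2=A_1[\tau,u_1,\dots,u_m]/(y_1-\tau u_1,\dots,y_m-\tau u_m).$$
Then $A_2/\tau=R[u_1,\dots,u_m]$, and $A_2[1/\tau]=A_1[\tau^{\pm1}]$ is flat over $A$. The localization of $A_2$ at the prime $(\pi,\tau)$ is regular of dimension two, with parameters $\pi,\tau$.

By [EGA, $0_{\mathrm{III}}$, 10.3.1], this localization has a flat, complete, noetherian local extension $A_3$ with maximal ideal $(\pi,\tau)$ and algebraically closed residue field. The ring $A_3$ is again regular of dimension two. Put $R'=A_3/\tau$.

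The ring $A_3[1/\tau]$ has dimension one and is flat over $A$. By going-down, its primes contract to primes of $A$ of height at most one. Finally, put
$$\mathcal O=A_3((t^{\mathbb R}))/(\tau-t).$$
By Lemma 3.2 this is a Hahn disc over $R'$, and (1) holds. Since $\tau$ becomes a unit, the map $A\to\mathcal O$ factors through $A_3[1/\tau]$. This proves (2). ∎

*Proof of Theorem B.* We compare coefficients at a prime divisor of $Y$. So we may assume that $Y=\operatorname{Spec}R$ for a discrete valuation ring $R$, that $X=\operatorname{Spec}A$, and that $A\to R$ is local. Let $D_i=\{h_i=0\}$ be the prime divisors contained in $X\setminus U$. We must show that
$$a(\mathcal F|_K)\le\sum_ia_{D_i}(\mathcal F)\,v(h_i). \tag{6.1}$$

We may assume that the coefficients are finite. Indeed, let $T$ be a stable lattice in a $\mathbb Q_\ell$-representation $V$ of $\pi_1(U)$. The invariants of any subgroup $Q$ are cut out by finitely many linear equations over $\mathbb Z_\ell$. Hence $\lambda((T/\ell^N)^Q)=N\dim V^Q+O(1)$. For each valuation in (6.1), the groups $G^r$ have only finitely many images in $\operatorname{GL}(T)$. So $a(T/\ell^N)/N\to a(V)$.

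By (F2), we may assume that $R$ is complete with perfect residue field. Apply Lemma 6.1. By (F2) again, we may replace $R$ by $R'$.

The valuation ring of $v_0$ in $\Omega$ contains $\mathcal A$, so its spectrum maps to $X$. Its closed point maps to the image of $\operatorname{Spec}K$, which lies in $U$. So the whole spectrum maps into $U$. The pullback of $\mathcal F$ to $\Omega$ is therefore a module $M$ for a finite Galois extension $L/\Omega$ unramified at $v_0$, and $M_K=\mathcal F|_K$.

Let $\xi$ be a point of the Hahn disc. By Lemma 6.1(2), it maps either into $U$ or to the generic point of some $D_i$. In the first case $a_\xi(M)=0$. In the second, $A_{(h_i)}\to\mathcal O_{(\xi)}$ is an extension of discrete valuation rings of index $\operatorname{ord}_\xi h_i$. Then (F1) gives $a_\xi(M)\le a_{D_i}(\mathcal F)\operatorname{ord}_\xi h_i$.

By Theorem 5.1 and (3.2),
$$a(\mathcal F|_K)\le\sum_\xi a_\xi(M)\le\sum_ia_{D_i}(\mathcal F)\sum_\xi\operatorname{ord}_\xi h_i\le\sum_ia_{D_i}(\mathcal F)\deg h_i .$$
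The image of $h_i$ in $R$ is nonzero, so it is the leading coefficient of $h_i$ in $\mathcal O$. Thus $\deg h_i=v(h_i)$, which proves (6.1). ∎

## 7. Applications

**Corollary 7.1.** *Let $X$ be a regular noetherian $\mathbb Z[1/\ell]$-scheme. Let $\varphi:\mathcal Z\to X$ be proper and flat, and smooth of relative dimension $m$ over the complement $U$ of prime divisors $D_1,\dots,D_s$. Suppose that the generic point of $D_i$ has characteristic zero. Suppose also that the geometric fibre there has $\delta_i$ ordinary double points and no other singularities. Then every $x:\operatorname{Spec}R\to X$ with generic point in $U$ satisfies*
$$a\big(H^m(\mathcal Z_{x,\bar K},\mathbb Q_\ell)\big)\le\sum_i\delta_i\,v(x^*D_i).$$

*Proof.* The sheaf $\mathcal F=R^m\varphi_*\mathbb Q_\ell$ is lisse on $U$, and its formation commutes with base change. Over the strict henselization at the generic point of $D_i$, consider the vanishing cycle sequence
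$$H^m(\mathcal Z_{\bar s},\mathbb Q_\ell)\to H^m(\mathcal Z_{\bar\eta},\mathbb Q_\ell)\to H^m(\mathcal Z_{\bar s},R\Phi\,\mathbb Q_\ell).$$
Inertia acts trivially on the first term. The last term has dimension $\delta_i$ [SGA7, Exp. XV]. There is no wild inertia, because the residue characteristic is zero. Hence $a_{D_i}(\mathcal F)\le\delta_i$, and Theorem B applies. ∎

The proof uses flatness only over $U$ and over the generic points of the $D_i$.

*Proof of Theorem A.* Let $X$ be the affine space of forms of degree $d$ over $\mathbb Z[1/\ell]$, and let $\mathcal Z$ be the universal hypersurface. It is proper over $X$, and flat away from the zero form. The locus of singular forms is the prime divisor $\Delta=0$. Its generic point has characteristic zero, and the hypersurface there has exactly one singularity, an ordinary double point [PS, §2 and Proposition 5.1]. Apply Corollary 7.1, with the remark following it, to the point $x=f$.

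For a plane curve, $H^1$ is dual to the rational Tate module of the Jacobian. The global statement follows by applying the inequality at each prime. ∎

**Corollary 7.2.** *Let $C/K$ be a smooth hyperelliptic curve of genus $g$ with equation $y^2+h(x)y=f(x)$, where $h,f\in R[x]$, $\deg h\le g+1$ and $\deg f\le2g+2$. In every residue characteristic,*
$$a\big(H^1(C_{\bar K},\mathbb Q_\ell)\big)\le v(\Delta(h,f)),$$
*where $\Delta(h,f)$ is the integral polynomial $2^{-4(g+1)}\operatorname{disc}_{2g+2}(4f+h^2)$.*

*Proof.* The universal curve over the affine space of pairs $(h,f)$ is proper and flat. It is smooth exactly where $\Delta(h,f)\ne0$ [Li2]. There are smooth members in every characteristic, so no prime number divides this polynomial. Over $\mathbb Q$ it is irreducible. At its generic zero, the binary form $4f+h^2$ has one double root and otherwise simple roots, so the curve has a single node. Apply Corollary 7.1. ∎

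Finally, we obtain the corresponding bound for Swan conductors.

**Corollary 7.3.** *Let $X$, $U$ and $\mathcal F$ be as in Theorem B. Suppose that $X\setminus U=\bigcup D_i$ is a divisor with simple normal crossings. Let $R$ have perfect residue field, and let $x:\operatorname{Spec}R\to X$ have generic point in $U$. Then*
$$\operatorname{Sw}(x^*\mathcal F)\le\sum_i\operatorname{Sw}_{D_i}(\mathcal F)\,v(x^*D_i).$$

*Proof.* We may assume that $R$ is complete with algebraically closed residue field, that $X=\operatorname{Spec}A$ with $A\to R$ local, and that $D_i=\{h_i=0\}$. For $N$ invertible in $R$, the ring $A_N=A[T_i]/(T_i^N-h_i)$ is regular. The point $x$ lifts to $A_N$ over the tame extension of $K$ of degree $N$. The normalized valuation of $T_i$ in that extension is $v(h_i)$. Theorem B and (F3) give
$$N\operatorname{Sw}(x^*\mathcal F)\le\sum_i\big(N\operatorname{Sw}_{D_i}(\mathcal F)+\lambda(\mathcal F)\big)\,v(h_i).$$
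Divide by $N$ and let $N\to\infty$. ∎
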